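\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\g}{\mathfrak g}\newcommand{\h}{\mathfrak h}\newcommand{\f}{\mathfrak f}
\newcommand{\n}{\mathfrak n}\newcommand{\kk}{\mathfrak k}
\newcommand{\Oc}{\mathcal O}\newcommand{\Kc}{\mathcal K}\newcommand{\Sc}{\mathcal S}
\newcommand{\Bc}{\mathcal B}\newcommand{\Jc}{\mathcal J}
\newcommand{\Tr}{\operatorname{Tr}}\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\br}[2]{#1{:}#2}

\begin{document}

\title[$C^*$-rigidity of nilpotent Lie groups]{The sharp dimension bound in the isomorphism problem for $C^*$-algebras of nilpotent Lie groups}
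\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the isomorphism problem for $C^*$-algebras of simply connected nilpotent Lie groups in the negative. In every dimension $\ge7$ there is a continuum of pairwise non-isomorphic such groups with isomorphic $C^*$-algebras. The bound is optimal: within the class of exponential Lie groups, every nilpotent Lie group of dimension $\le6$ is determined by the Morita equivalence class of its $C^*$-algebra. We also show that the topology of the unitary dual determines the dimension of any nilpotent Lie group.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{isomorphism problem} asks whether a connected simply connected nilpotent Lie group $G$ can be reconstructed from its $C^*$-algebra $C^*(G)$. It was stated by Lin and Ludwig \cite{LL13}, who found counterexamples among exponential Lie groups. Related problems in the nilpotent setting have positive answers. Nilpotent Lie algebras are determined by their enveloping algebras \cite{CPRW24}, and finitely generated torsion-free two-step nilpotent groups by their $C^*$-algebras \cite{ER18}.

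A systematic study was begun by I.~and D.~Belti\c t\u a \cite{BB21}, to whom the following notion is due.

\begin{definition}
An exponential Lie group $G$ is \emph{stably $C^*$-rigid} if it is isomorphic to every exponential Lie group $G'$ such that $C^*(G')$ is Morita equivalent to $C^*(G)$.
\end{definition}

They proved this property for all nilpotent Lie groups of dimension $\le5$, for products of Heisenberg and abelian groups, for the filiform groups, and for two further groups of dimension $6$. Later they distinguished the Heisenberg groups from all simply connected Lie groups \cite{BB25a,BB25b}, and found non-isomorphic $7$-dimensional nilpotent groups with homeomorphic unitary duals \cite{BB25b}. The problem for $C^*$-algebras is recorded as open in \cite{BB25c}. There the dimension is recovered from $C^*(G)$ within the class of nilpotent groups with an abelian subgroup of codimension one.

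\subsection*{Main results and structure of this paper}
Section~\ref{prelim} fixes the notation and studies limits of coadjoint orbits. In Section~\ref{topo} we use these limits to recover the dimension in general.

\begin{theorem}\label{thmA}
Let $G$ be a nilpotent and $G'$ an exponential Lie group, and let $\Psi\colon\widehat G\to\widehat{G'}$ be a homeomorphism. Then $G'$ is nilpotent, $\Psi$ maps the characters of $G$ onto those of $G'$, and
$$\dim\g=\dim\g',\qquad \dim[\g,\g]=\dim[\g',\g'].$$
\end{theorem}

In each fixed dimension the problem thus becomes a comparison between groups of that dimension. We carry it out up to dimension $6$ in Section~\ref{low}. The Lie algebras are labelled as in \cite{dG07}.

\begin{theorem}\label{thmB}
Every nilpotent Lie group of dimension $\le6$ is stably $C^*$-rigid. All but four of these groups are determined among the exponential Lie groups by the topology of their unitary duals. The exceptions form the two pairs $\{L_{6,13},L_{6,24}(-1)\}$ and $\{L_{6,14},L_{6,15}\}$, and the groups in each pair have homeomorphic duals.
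\end{theorem}

Section~\ref{flex} shows that this range of dimensions cannot be enlarged.

\begin{theorem}\label{thmC}
For $0<s\le1$, let $G_s$ be the $7$-dimensional nilpotent Lie group whose Lie algebra has the nonzero brackets
\begin{gather*}
[X_1,X_2]=Y_3,\quad [X_2,X_3]=Y_1,\quad [X_3,X_1]=Y_2,\\
[X_1,Y_1]=Z,\quad [X_2,Y_2]=sZ,\quad [X_3,Y_3]=-(1+s)Z .
\end{gather*}
For every $m\ge0$ the groups $G_s\times\RR^m$ are pairwise non-isomorphic, and their $C^*$-algebras are all $*$-isomorphic.
\end{theorem}

These Lie algebras are known from the classification in dimension $7$ \cite{Go98}. We deduce Theorem~\ref{thmC} from a uniqueness result for asymptotic morphisms into the compact operators. Its proof follows Schafhauser's trace-kernel strategy \cite{Sc20} and uses the stable uniqueness theorem of Dadarlat and Eilers \cite{DE01}. The closest earlier result is that of Hua and White \cite{HW26}, which covers unital maps into ultraproducts of matrix algebras. We need a continuous parameter, a nonunital domain and an unbounded trace, and we prove that version here.

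\section{Preliminaries and technical results}\label{prelim}

\subsection{General notation and terminology}
Nilpotent Lie groups are always connected and simply connected. We write $\Kc$ for the compact operators on a separable infinite-dimensional Hilbert space $H$. Morita equivalent separable $C^*$-algebras are stably isomorphic, so their spectra are homeomorphic.

For nilpotent $G$ we identify $X:=\widehat G$ with $\g^*/G$ \cite{Br73}. The quotient map $q\colon\g^*\to X$ is open. Elements of $\g$ are viewed as linear functions on the Poisson manifold $\g^*$, and $\g(\xi)$ is the isotropy algebra at $\xi$. We put
$$\delta(\Oc):=\dim\Oc,\qquad X_d:=\delta^{-1}(d),\qquad b:=\dim\g/[\g,\g].$$
The set of characters $X_0\simeq\RR^b$ is closed. The set where $\delta$ takes its maximum $\delta_{\max}$ is open and dense. We use three standard facts.

\begin{enumerate}[(O1)]
\item Each coadjoint orbit is a closed submanifold diffeomorphic to some $\RR^d$ \cite[\S3.1]{CG90}.
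\item There is a finite partition of $\g^*$ into invariant \emph{layers} $\Omega_1,\Omega_2,\dots$ such that each union $\Omega_1\cup\dots\cup\Omega_i$ is Zariski open. Moreover there are homeomorphisms $\Omega_i\simeq\Lambda_i\times\RR^{j_i}$ taking the orbits to the fibres over $\Lambda_i$. For $i=1$ this is a diffeomorphism, and $\Lambda_1$ is open in $\RR^{\dim\g-\delta_{\max}}$ \cite[Thm.~3.1.14]{CG90}.
\item For every bounded $B\subseteq\g^*$ there is a constant $K$ such that, for all $\Oc\in X_d$ and $0<\varepsilon\le1$, the set $\Oc\cap B$ is covered by $K\varepsilon^{-d}$ balls of radius $\varepsilon$. This holds because the orbits form a semialgebraic family \cite[Cor.~5.7]{YC04}.
\end{enumerate}

\subsection{Limit sets of coadjoint orbits}
A convergent sequence $(\Oc_n)$ in $X$ is \emph{properly convergent} if all its cluster points are limits. Its set of limits $L$ is then called a \emph{limit set}, and
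$$q^{-1}(L)=\{\xi\mid \operatorname{dist}(\xi,\Oc_n)\to0\}.$$
Every convergent sequence has a properly convergent subsequence. A \emph{$k$-cell} is a subspace homeomorphic to $[0,1]^k$. For earlier results in the direction of (ii) below, see \cite{Lu90,BB21,BB25c}.

\begin{lemma}\label{limit}
Let $L$ be the limit set of a properly convergent sequence $(\Oc_n)$ in $X_d$.
\begin{enumerate}[{\rm(i)}]
\item If $L$ contains a $k$-cell on which $\delta\ge j$, then $j+k\le d$.
\item A point $\Oc\in L$ is isolated in $L$ if and only if $\delta(\Oc)=d$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bound (O3) passes to $q^{-1}(L)$, with a larger constant. Hence the bounded parts of $q^{-1}(L)$ have finite $d$-dimensional Hausdorff measure, and so topological dimension $\le d$.

(i) The first $q(\Omega_i)$ that meets the cell does so in a relatively open set, hence contains a smaller $k$-cell. By (O2), $q^{-1}(L)$ contains a $(k+j_i)$-cell, and $j_i\ge j$.

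(ii) Fix $\xi\in\Oc$ and a complement $W$ of $\g(\xi)$ in $\g$.

Let $\delta(\Oc)=d$, and suppose that there are $\xi_i\to\xi$ lying on distinct orbits in $L$. For small $r$, the discs $\{\Ad^*(\exp w)\xi_i\mid w\in W,\ |w|\le r\}$ converge in $C^1$ to an embedded $d$-disc. They are disjoint and their $d$-measures are bounded below. This contradicts the first paragraph.

Now let $\delta(\Oc)=j<d$, and suppose that $\Oc$ is isolated in $L$. Put $S:=\xi+W^\perp$. For $\eta$ near $\xi$ the form $\eta([\cdot,\cdot])$ is nondegenerate on $W$. Thus, near $\xi$, the slice $S$ meets every orbit transversally in a symplectic submanifold of codimension $j$. Choose a small closed ball $B\subseteq S$ about $\xi$ with $B\cap q^{-1}(L)=\{\xi\}$. The saturation of $B$ is a neighbourhood of $\xi$, so $\Oc_n$ meets $B$ for large $n$. By proper convergence it misses $\partial B$ for large $n$. Then $\Oc_n\cap B$ is a nonempty compact symplectic submanifold of $\Oc_n$, without boundary and of dimension $d-j>0$. By (O1) the symplectic form of $\Oc_n$ is exact, which contradicts Stokes' theorem.
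\end{proof}

\section{Topological characterization of the dimension}\label{topo}

Let $\Psi\colon X\to X'$ be a homeomorphism between the duals of two nilpotent Lie groups, and put $e:=\delta'\circ\Psi$.

\begin{lemma}\label{loc}
The function $e$ is locally constant on each $X_d$. Moreover $\Psi(X_0)=X'_0$ and $\Psi(X_{\delta_{\max}})=X'_{\delta'_{\max}}$.
\end{lemma}

\begin{proof}
Let $\Oc_n\to\Oc$ in $X_d$. Take any properly convergent subsequence on which $e$ is constant. Lemma~\ref{limit}(ii), applied first in $X$ and then in $X'$, shows that this constant is $e(\Oc)$. This proves the first assertion. The same lemma shows that $X_{\delta_{\max}}$ consists of the points which are isolated in every limit set containing them. This proves the last assertion.

Let $\Oc'\in\Psi(X_0)$. The function $\delta'$ is constant along the path $t\Oc'$, $0<t\le1$. By the first assertion for $\Psi^{-1}$, this path lies in the closed set $\Psi(X_0)$. Hence $\{0\}\in\Psi(X_0)$. Since $X_0$ is connected, $e=0$ on $X_0$. By symmetry $\Psi(X_0)=X_0'$.
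\end{proof}

\begin{lemma}\label{max}
For an ideal $\h$ of $\g$, let $d_\h$ be the largest dimension of an orbit in $\h^\perp$. There is a nonempty open subset $U_\h$ of $\h^\perp$ on which $e\circ q\ge\delta\circ q=d_\h$.
\end{lemma}

\begin{proof}
We use induction on $\dim\g/\h$, the case $\h=\g$ being trivial. Choose an ideal $\kk\supset\h$ with $\dim\kk/\h=1$. Then $\kk^\perp$ is the kernel of an invariant linear function $z$ on $\h^\perp$. Put $d:=d_\h$ and $j:=d_\kk$. By Lemma~\ref{loc} it suffices to find one $d$-dimensional orbit in $\h^\perp$ on which $e\ge d$. If $d=j$, take an orbit that meets $U_\kk$.

Let $d>j$, and let $\Pi$ be the Poisson bivector of $\h^\perp$. Write $\Pi^{d/2}=z^m\Xi$, where $\Xi$ is a polynomial $d$-vector field that does not vanish identically on $\kk^\perp$. Choose $\xi\in U_\kk$ in the first layer of $\kk^\perp$ with $\Xi(\xi)\ne0$.

Near $\xi$ and off $\kk^\perp$, the field $\Xi$ is decomposable and defines the tangent spaces of the orbits. By continuity, it defines a smooth involutive distribution of rank $d$ on a whole neighbourhood of $\xi$. This distribution is annihilated by $dz$ and contains the tangent spaces of the orbits. In a Frobenius chart, the plaque $P$ through $\xi$ lies in $\kk^\perp$. It is the limit of the plaques through points $\xi_n\to\xi$ with $z(\xi_n)\ne0$, and these are pieces of $d$-dimensional orbits. So $q(\xi_n)$ converges to every point of $q(P)$.

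Take a small $(d-j)$-disc in $P\cap U_\kk$ through $\xi$, transversal in $P$ to the orbit of $\xi$. By (O2) for $\g/\kk$, its image under $q$ is a $(d-j)$-cell, and $e\ge j$ there. Apply Lemma~\ref{limit}(i) in $X'$ to a properly convergent subsequence of $\Psi(q(\xi_n))$ on which $\delta'$ is constant. We get $e(q(\xi_n))\ge(d-j)+j=d$ along that subsequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
The points of $\widehat{G'}$ are closed, and an exponential group with this property is nilpotent \cite[Lemma~4.1]{BB21}. Lemma~\ref{loc} and invariance of domain give the assertion on characters and $b=b'$. Lemma~\ref{max} with $\h=0$, together with symmetry, gives $\delta_{\max}=\delta'_{\max}$. Finally, the dense open sets $\Psi(\Lambda_1)$ and $\Lambda_1'$ intersect. Hence $\dim\g-\delta_{\max}=\dim\g'-\delta'_{\max}$.
\end{proof}

\section{Nilpotent Lie groups of dimension $\le6$}\label{low}

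By Section~\ref{topo}, the numbers $\dim\g$, $b$ and $\delta_{\max}$ are invariants of the space $X$. In dimension $\le6$ so is the partition $X=X_0\sqcup X_2\sqcup X_4$.

We use the classification \cite{dG07}, which has $34$ real Lie algebras in dimension $6$. The symbol $\br{ij}{k}$ means $[x_i,x_j]=x_k$, and $\br{ij}{\epsilon k}$ means $[x_i,x_j]=\epsilon x_k$. The filiform algebra $\f_r$ has the brackets $[x_1,x_i]=x_{i+1}$ for $2\le i<r$. We shall also need
\begin{align*}
L_{5,8}&=(\br{12}4,\br{13}5), & L_{5,9}&=(\br{12}3,\br{13}4,\br{23}5),\\
L_{6,25}&=(\br{12}3,\br{13}5,\br{14}6), & L_{6,26}&=(\br{12}4,\br{13}5,\br{23}6).
\end{align*}

\subsection{Groups with small orbits}
The two-dimensional orbits of $\f_r$ are the sets
$$\Oc_p=\{(x_1,p(t),p'(t),\dots,p^{(r-2)}(t))\mid x_1,t\in\RR\},$$
where $p$ is a nonconstant polynomial of degree $\le r-2$. For such a polynomial $P$, put $p_n(t):=nP(t/n)$. Evaluating at $t=ns$ gives
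\begin{equation}\label{fili}
\Oc_{p_n}\to q(0,0,P'(s),0,\dots,0)\quad\text{for every real root $s$ of $P$}.
\end{equation}

\begin{lemma}\label{small}
Let $G,G'$ be nilpotent Lie groups of dimension $\le6$ with homeomorphic duals. If $\dim G\le5$ or $\delta_{\max}\le2$, then $G\simeq G'$.
\end{lemma}

\begin{proof}
The case $\dim G\le5$ is in \cite{BB21}, and we treat it along with the other one. The three $5$-dimensional algebras with $\delta_{\max}=4$ have $b=4,3,2$. The algebras with $\delta_{\max}=2$ are the products of abelian algebras with $\f_3,\dots,\f_6$, $L_{5,8}$, $L_{5,9}$, $L_{6,25}$, $L_{6,26}$. Hence $\dim\g$ and $b$ leave only the following ambiguities, where $k=0,1$:
$$\{\f_4\times\RR^{k+1},\,L_{5,8}\times\RR^k\},\quad\{\f_5,\,L_{5,9}\},\quad\{\f_5\times\RR,\,L_{5,9}\times\RR,\,L_{6,25},\,L_{6,26}\}.$$

Let $m$ be the supremum of $|L\cap X_2|$ over the limit sets $L$ of sequences in $X_2$.
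\begin{itemize}
\item The two-step algebras $L_{5,8}\times\RR^k$ and $L_{6,26}$ have $m=1$, because their two-dimensional orbits are affine planes.
\item The other algebras displayed have $\f_4$ as a quotient. So $m\ge2$, by \eqref{fili} with $P(s)=s(s-1)$.
\item For $\f_5\times\RR^k$, the choice $P(s)=s(s-1)(s-3)$ gives $m\ge3$; compare \cite{Lu90}.
\item For $L_{5,9}\times\RR^k$ we have $m\le2$. Indeed, a joint level set of the central coordinates and of the invariant $x_3^2/2+x_1x_5-x_2x_4$ contains at most two orbits of dimension $2$.
\end{itemize}

It remains to separate $L_{6,25}$ from the two products with $\RR$. In such a product, some pairs of characters have disjoint neighbourhoods. In $L_{6,25}$, an orbit with $x_5=0$ and $(x_3,x_6)=\varepsilon(a,a')\ne0$ is a plane. It is spanned by the $x_1$-direction and the direction $(a,a')$ in the variables $(x_2,x_4)$. Letting $\varepsilon\to0$, we see that any two characters lie in a common limit set.
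\end{proof}

\subsection{Six-dimensional groups with four-dimensional orbits}
There are $25$ such groups. Put $\Sigma:=X\setminus X_4$. A \emph{boundary set} is a limit set of a sequence in $X_4$ which is contained in $\Sigma$. We describe subsets of $X$ by their preimages in $\g^*$.

\begin{lemma}\label{big}
Two distinct groups among these $25$ have homeomorphic duals if and only if they form one of the two pairs in Theorem~\ref{thmB}.
\end{lemma}

\begin{proof}
We sort the groups by the number of connected components of $X_4$.

\smallskip
\emph{Case 1: two components.} This case consists of the $16$ algebras in the table.

\begin{center}\small
\begin{tabular}{|l|l|c|l|l|l|}\hline
$\g$&brackets&$z$&$C$&$\g/\RR z$&\\\hline
$L_{6,4}$&$\br{12}5,\br{34}5$&$x_5$&$x_6$&$\RR^5$&P\\\hline
$L_{6,5}$&$\br{12}3,\br{13}5,\br{24}5$&$x_5$&$x_6$&$\f_3\times\RR^2$&P\\
$L_{6,22}(0)$&$\br{12}5,\br{13}6,\br{34}5$&$x_5$&$x_6$&&--\\
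$L_{6,10}$&$\br{12}3,\br{13}6,\br{45}6$&$x_6$&$zx_2-x_3^2/2$&&IDP\\\hline
$L_{6,6}$&$\br{12}3,\br{13}4,\br{14}5,\br{23}5$&$x_5$&$x_6$&$\f_4\times\RR$&P\\
$L_{6,24}(0)$&$\br{12}3,\br{13}5,\br{23}6,\br{24}5$&$x_5$&$x_6$&&--\\
$L_{6,11}$&$\br{12}3,\br{13}4,\br{14}6,\br{23}6,\br{25}6$&$x_6$&$z(x_3-x_5)-x_4^2/2$&&IDP\\
$L_{6,12}$&$\br{12}3,\br{13}4,\br{14}6,\br{25}6$&$x_6$&$zx_3-x_4^2/2$&&ID\\\hline
$L_{6,23}$&$\br{12}3,\br{13}5,\br{14}6,\br{24}5$&$x_5$&$x_6$&$L_{5,8}$&--\\
$L_{6,19}(1)$&$\br{12}4,\br{13}5,\br{24}6,\br{35}6$&$x_6$&$zx_1+(x_4^2+x_5^2)/2$&&IP\\
$L_{6,19}(-1)$&$\br{12}4,\br{13}5,\br{24}6,\br{35}{-6}$&$x_6$&$zx_1+(x_4^2-x_5^2)/2$&&D\\
$L_{6,20}$&$\br{12}4,\br{13}5,\br{15}6,\br{24}6$&$x_6$&$zx_3-x_5^2/2$&&IDP\\\hline
$L_{6,16}$&$\br{12}3,\br{13}4,\br{14}5,\br{25}6,\br{34}{-6}$&$x_6$&$zx_1+x_3x_5-x_4^2/2$&$\f_5$&D\\
$L_{6,17}$&$\br{12}3,\br{13}4,\br{14}5,\br{15}6,\br{23}6$&$x_6$&$zx_4-x_5^2/2$&&ID\\\hline
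$L_{6,21}(1)$&$\br{12}3,\br{13}4,\br{23}5,\br{14}6,\br{25}6$&$x_6$&$zx_3-(x_4^2+x_5^2)/2$&$L_{5,9}$&I\\
$L_{6,21}(-1)$&$\br{12}3,\br{13}4,\br{23}5,\br{14}6,\br{25}{-6}$&$x_6$&$zx_3-(x_4^2-x_5^2)/2$&&D\\\hline
\end{tabular}
\end{center}

In each row $z$ and $C$ are invariant, and a $4\times4$ Pfaffian of the bracket matrix equals $\pm z^2$. For $z\ne0$ the level sets of $(z,C)$ are graphs over $\RR^4$, hence single orbits. The set $\Sigma=\{z=0\}$ is the dual of the $5$-dimensional quotient. By Lemma~\ref{small}, only algebras in the same block need to be compared.

Write $C=z\ell+Q$, where $\ell$ is linear (possibly zero) and $Q$ does not involve $z$. Consider a properly convergent sequence of orbits with parameters $(z_n,C_n)\to(0,c)$. Its limit set lies in $\Sigma\cap\{Q=c\}$. By the intermediate value theorem, it contains every point of this set that is not a local extremum of $Q$. So it is the whole level set, unless $Q$ is a semidefinite quadratic form and $c=0$.

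In the latter case, pass to a subsequence on which $z_n$ has constant sign and $C_n/z_n$ converges in $[-\infty,\infty]$. The equation $Q=C_n-z_n\ell$ shows that the boundary sets obtained are exactly
$$\{Q=0\},\qquad\{Q=0,\ \ell\le a\},\qquad\{Q=0,\ \ell\ge a\}\qquad(a\in\RR).$$

From this description one reads off which of the following topological properties hold:
\begin{itemize}
\item[(I)] some boundary set is properly included in another;
\item[(D)] some boundary set is disconnected;
\item[(P)] some boundary set contains some, but not all, of the characters.
\end{itemize}
The answer is in the last column. It separates the algebras within each block.

\smallskip
Six of the remaining nine algebras have $x_5,x_6$ central. Their four-dimensional orbits are the fibres of $(x_5,x_6)$ on which the Pfaffian below is nonzero. Here $\epsilon=\pm1$.

\begin{center}\small
\begin{tabular}{|l|l|c|c|}\hline
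$\g$&brackets&Pfaffian&$b$\\\hline
$L_{6,22}(\epsilon)$&$\br{12}5,\br{13}6,\br{24}{\epsilon6},\br{34}5$&$x_5^2-\epsilon x_6^2$&4\\
$L_{6,24}(\epsilon)$&$\br{12}3,\br{13}5,\br{14}{\epsilon6},\br{23}6,\br{24}5$&$\epsilon x_6^2-x_5^2$&3\\
$L_{6,19}(0)$&$\br{12}4,\br{13}5,\br{24}6$&$-x_5x_6$&3\\
$L_{6,21}(0)$&$\br{12}3,\br{13}4,\br{23}5,\br{14}6$&$x_5x_6$&2\\\hline
\end{tabular}
\end{center}

\emph{Case 2: four components.} These are $L_{6,22}(1)$, $L_{6,24}(1)$, $L_{6,19}(0)$ and $L_{6,21}(0)$. Only the two with $b=3$ need to be compared. The fibre $L_0=\{x_5=x_6=0\}$ is the only boundary set containing a character. The set $\Sigma\setminus L_0$ has four components $Y$, which lie over four half-lines.

For $L_{6,19}(0)$, two of the sets $(Y\cup L_0)\cap X_2$ lie in the dual of the two-step quotient $L_{5,8}$, and are therefore Hausdorff. For $L_{6,24}(1)$, the quotients by $x_5-x_6$ and by $x_5+x_6$ are both isomorphic to $\f_4\times\RR$. By \eqref{fili} with $P(s)=\pm s(s-1)$, none of the four sets is Hausdorff.

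\smallskip
\emph{Case 3: $X_4$ is connected.} These are $L_{6,22}(-1)$, $L_{6,24}(-1)$ and the three algebras below, where $z=x_6$.

\begin{center}\small
\begin{tabular}{|l|l|l|c|}\hline
$\g$&brackets&invariant $C$&$b$\\\hline
$L_{6,13}$&$\br{12}3,\br{13}5,\br{24}5,\br{15}6,\br{34}6$&$z^2x_2-zx_3x_5+x_5^3/3$&3\\
$L_{6,14}$&$\br{12}3,\br{13}4,\br{14}5,\br{23}5,\br{25}6,\br{34}{-6}$&$z^2x_1+z(x_3x_5-x_4^2/2)-x_5^3/3$&2\\
$L_{6,15}$&$\br{12}3,\br{13}4,\br{14}5,\br{23}5,\br{15}6,\br{24}6$&$z^2x_3-zx_4x_5+x_5^3/3$&2\\\hline
\end{tabular}
\end{center}

The value of $b$ leaves only the two pairs in the statement. In all five cases $\Sigma=\{x_5=x_6=0\}$. It is the dual of $\f_3\times\RR$ when $b=3$, and of $\f_4$ when $b=2$.

For the last three algebras, $(z,C)$ is a submersion off $\Sigma$ whose fibres are the orbits. It identifies $X_4$ with $\RR^2\setminus\{0\}$. A sequence in $X_4$ with a limit in $\Sigma$ satisfies $(z_n,C_n)\to0$. Conversely, such a sequence converges to every point of $\Sigma$: for fixed $x_1,\dots,x_4$, the cubic equation $C=C_n$ has a real root $x_5$ tending to $0$. The same description holds for $L_{6,24}(-1)$, with $(x_5,x_6)$ in place of $(z,C)$. It determines all convergent sequences, hence the topology. So the duals in each pair are homeomorphic.
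\end{proof}

\subsection{Limit measures}
We separate the two remaining pairs by the asymptotics of traces, a tool that goes back to \cite{Lu90}. Let $\mathcal P$ be the Pedersen ideal of $C^*(G)\otimes\Kc$, that is, its smallest dense ideal. We call a nonzero Borel measure $\mu$ on $X$ a \emph{limit measure} of a sequence $(\pi_n)$ if, for some $r_n>0$,
$$r_n\Tr\pi_n(a)\to\int\Tr\rho(a)\,d\mu(\rho)<\infty\qquad(a\in\mathcal P_+).$$
The trace on the right determines $\mu$ \cite[\S8.8]{Di77}. Hence a limit measure is unique up to a constant factor. Stable isomorphisms carry limit measures to limit measures. Let $\beta_\Oc$ denote the canonical (Liouville) measure of $\Oc$.

\begin{lemma}\label{kir}
If $r_n\beta_{\Oc_n}$ converges as a tempered distribution to a nonzero tempered measure $\int\beta_\Oc\,d\mu(\Oc)$, then $\mu$ is a limit measure of $(\Oc_n)$.
\end{lemma}

\begin{proof}
Put $T_n:=r_n\Tr\pi_n$ and $T:=\int\Tr\rho\,d\mu(\rho)$. Kirillov's character formula gives $T_n\to T$ on finite matrices of Schwartz functions. For such matrices $f,g$ and arbitrary $x,y$ we have
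$$|T_n(xfyg)|\le\|x\|\,\|y\|\,T_n(f^*f)^{1/2}\,T_n(g^*g)^{1/2},$$
and likewise for $T$. By approximation and the trace property, $T_n\to T$ on all products $xfygx'$. These span a dense ideal, which contains $\mathcal P$.
\end{proof}

\begin{lemma}\label{two}
Let $\g=L_{6,13}$ and $v=x_3$, or $\g=L_{6,15}$ and $v=x_4$. Let $\mu_0$ be the Plancherel measure on $\Sigma$, viewed as the dual of the $4$-dimensional quotient. Then $\mu_0$ and $w(v)\mu_0$ are limit measures of sequences in $X_4$ that converge to the points of $\Sigma$. Here $w$ is a function that is bounded on $(-\infty,0)$ and tends to $\infty$ as $v\downarrow1$.
\end{lemma}

\begin{proof}
The measure $\int\beta_\Oc\,d\mu_0(\Oc)$ is Lebesgue measure in $x_1,\dots,x_4$. So the flat orbits with $z=0$ and $x_5\to0$ give $\mu_0$.

In both cases $C=z^2u-zvx_5+x_5^3/3$, with $u=x_2$ or $u=x_3$ respectively. Let $x'$ denote the other two of $x_1,\dots,x_4$. Take the orbit with $z=\varepsilon^2$ and $C=-2\varepsilon^3/3$. Up to a fixed constant, its Liouville measure is $z^{-2}dx'\,dv\,dx_5$. Put $x_5=\varepsilon y$ and use $(x',u,y)$ as coordinates. Then
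$$v=\frac{y^3+a}{3y}\quad\text{with } a=2+3\varepsilon u,\qquad \varepsilon^2\beta_\Oc=dx'\,du\,\frac{dy}{|y|}.$$

To pass to the limit against a Schwartz function, note that
$$\int\frac{dy}{|y|(1+|v|)}=\int\frac{3\,dy}{3|y|+|y^3+a|}\le K(1+|a|^{-1/2}).$$
For $|y|\le1$ the denominator is at least $|ya|^{1/2}$. For $|y|\ge1$, substitute $y^3$ and use the Cauchy--Schwarz inequality. Hence the region $|\varepsilon u|>1/3$ contributes $O(\varepsilon^2)$. On its complement $a\in[1,3]$, and dominated convergence applies.

The limit is $w(v)\,dx_1\cdots dx_4$ on $\Sigma$, where $w(v)\,dv$ is the image of $dy/|y|$ under $v=(y^3+2)/(3y)$. Explicitly,
$$w(v)=\sum_{y^3-3vy+2=0}\frac{3|y|}{2|y^3-1|},$$
the sum being over the real roots. For $v<0$ the only real root lies in $(-2^{1/3},0)$. As $v\downarrow1$, two roots tend to $1$. Since $v$ is invariant on $\Sigma$, Lemma~\ref{kir} completes the proof.
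\end{proof}

\subsection{Proof of Theorem~\ref{thmB}}
By Theorem~\ref{thmA} and Lemmas~\ref{small} and~\ref{big}, it remains to show that the $C^*$-algebras in each of the two pairs are not stably isomorphic.

For $L_{6,24}(-1)$ the orbits in $X_4$ are parallel affine spaces. By Lemma~\ref{kir}, all sequences in $X_4$ with a limit in $\Sigma$ have the same limit measure, up to a factor. By Lemma~\ref{two} this fails for $L_{6,13}$.

For the second pair, $\Sigma$ is the dual of $\f_4$. The points with $x_4\neq0$ are separated from all other points of $\Sigma$ by the invariants $x_4$ and $x_2x_4-x_3^2/2$. No other point of $\Sigma$ can be separated from all the rest, by \eqref{fili} and Lemma~\ref{limit}(ii). Hence any homeomorphism of the duals respects the unordered pair of components $\Sigma_\pm:=\{\pm x_4>0\}$.

Let $R$ be the linear map of $L_{6,14}$ that changes the signs of $x_2$ and $x_4$. It is an anti-automorphism, and it preserves $z$ and $C$. Thus $f\mapsto f\circ R$, tensored with transposition, defines a $*$-anti-automorphism of $C^*(G)\otimes\Kc$. By the character formula, it acts on $X$ by $R^*$. So it fixes every point of $X_4$ and interchanges $\Sigma_+$ and $\Sigma_-$.

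A stable isomorphism would transport this to an anti-automorphism for $L_{6,15}$ whose action $\kappa$ on the dual has the same two properties. It preserves $\mathcal P$ and each trace $\Tr\pi$ with $\pi\in X_4$. Hence both measures in Lemma~\ref{two} are $\kappa$-invariant, and $w\circ\kappa=w$ almost everywhere for $\mu_0$. This is impossible, since $w$ is bounded on $\Sigma_-$ but not essentially bounded on $\Sigma_+$. \qed

\section{Non-isomorphic groups with isomorphic $C^*$-algebras}\label{flex}

Let $N$ be a nilpotent Lie group of dimension $2k>0$. A \emph{symplectic cocycle} is a nondegenerate scalar $2$-cocycle $\omega$ on $\n$. It defines a central extension $G_\omega$ of $N$, with Lie algebra $\n\oplus\RR Z$ and bracket $[x,y]+\omega(x,y)Z$.

\begin{theorem}\label{sympl}
If $\omega_0$ and $\omega_1$ are joined by a continuous path of symplectic cocycles, then $C^*(G_{\omega_0})\simeq C^*(G_{\omega_1})$.
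\end{theorem}

\subsection{Quantizations}
Put $A:=C^*(N)$ and $\Sc:=C_c^\infty(N)$. The regular representation $\lambda$ is faithful on the unitization $\widetilde A$. Fix $d_t:=c_0t^k$ with $c_0>0$, and set $\|x\|_{2,t}:=(\Tr(x^*x)/d_t)^{1/2}$.

\begin{definition}
A \emph{quantization} is a family of linear $*$-preserving maps $\varphi_t\colon\Sc\to\Kc$, $t\ge1$, such that for all $f,g\in\Sc$:
\begin{enumerate}[(Q1)]
\item $\|\varphi_t(f)\|_{2,t}=\|f\|_2$, and $t\mapsto\varphi_t(f)$ is continuous in Hilbert--Schmidt norm;
\item $\varphi_t(f)\varphi_t(g)-\varphi_t(f*g)\to0$ as $t\to\infty$, both in $\|\cdot\|$ and in $\|\cdot\|_{2,t}$;
\item $\limsup_{t\to\infty}\|\varphi_t(f)\|\le\|f\|_A$.
\end{enumerate}
\end{definition}

Let $\Bc:=C_b([1,\infty),\Kc)$ and $\Bc_\infty:=\Bc/C_0([1,\infty),\Kc)$. A quantization induces a $*$-homomorphism $\varphi\colon A\to\Bc_\infty$. We extend the maps $\varphi_t$ to a linear $*$-preserving lift of $\varphi$, and put $\varphi_t(1)=1$.

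Since $C_0([1,\infty),\Kc)$ is contractible, $K_0(\Bc_\infty)\simeq K_0(\Bc)$. Evaluation at $t=1$ therefore defines an \emph{index map} $K_0(\Bc_\infty)\to\ZZ$. By Connes' Thom isomorphism in the form of \cite{FS81}, $A$ is $KK$-equivalent to $\CC$. Fix a generator $\gamma$ of $K_0(A)$. The \emph{index} of $\varphi$ is the index of $\varphi_*\gamma$.

\begin{proposition}\label{unique}
If two quantizations $\varphi,\psi$ have the same index, then there is a norm-continuous path of unitaries $u_t$ on $H$ with
$$\|u_t\varphi_t(a)u_t^*-\psi_t(a)\|\to0\qquad(a\in A).$$
\end{proposition}

The proof takes four lemmas. The first gives the conclusion in the trace norm.

\begin{lemma}\label{tracial}
For any two quantizations there is a norm-continuous path of unitaries $u_t$ with $\|u_t\varphi_t(f)u_t^*-\psi_t(f)\|_{2,t}\to0$ for all $f\in\Sc$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $F\subset\Sc$ be finite and $\varepsilon>0$. We claim that for every large $t$ some unitary $u$ satisfies $\|u\varphi_t(f)u^*-\psi_t(f)\|_{2,t}<\varepsilon$ for $f\in F$.

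Suppose this fails along $t_n\to\infty$, and fix a free ultrafilter. Let $\mathcal R$ be the $*$-algebra of sequences $(x_n)$ in $\Kc$ bounded in both $\|\cdot\|$ and $\|\cdot\|_{2,t_n}$, modulo those for which $\|x_n\|_{2,t_n}$ has ultralimit zero. As for any tracial ultraproduct, the elements with a representative of operator norm $\le r$ form a $\|\cdot\|_2$-complete set, on which multiplication is continuous. Both quantizations define $\|\cdot\|_2$-isometric $*$-homomorphisms $\Sc\to\mathcal R$.

Let $M:=\lambda(N)''$, with its Plancherel trace. By Kaplansky's theorem for Hilbert algebras \cite[Thm.~VI.1.26]{Ta03}, each element of $M\cap L^2(N)$ is an $L^2$-limit of a sequence in $\Sc$ that is bounded in $A$. By (Q3), both homomorphisms extend to $M\cap L^2(N)$.

Since $M$ is of type I, some finite-dimensional $*$-subalgebra of $M\cap L^2(N)$ approximates $F$ within $\varepsilon/3$ in $L^2$. The two images of its matrix units lift to sequences of matrix units in $\Kc$. Corresponding ranks agree up to $o(d_{t_n})$ along the ultrafilter, so they can be made equal without changing the classes in $\mathcal R$. The two systems are then unitarily conjugate, a contradiction.

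\emph{Step 2.} Fix $t$. Let $v$ be unitary, and let $x_1,\dots,x_m$ satisfy $\|x_i\|_{2,t}\le1$ and $\|[v,x_i]\|_{2,t}\le\varepsilon$. For every integer $l\ge2$ there is a norm-continuous path of unitaries $v_r$ from $1$ to $v$ with
\begin{equation}\label{log}
\|[v_r,x_i]\|_{2,t}^2\le l^2\varepsilon^2+8m/l .
\end{equation}
Indeed, let $\nu_i$ be the joint spectral measure on $\mathbb T^2$, at the vector $x_i$, of left and right multiplication by $v$. Then $\|[g(v),x_i]\|_{2,t}^2=\int|g(\zeta)-g(\zeta')|^2d\nu_i$ for bounded Borel $g$. Divide $\mathbb T$ into $l$ equal arcs. One of them, $I$, satisfies $\sum_i\nu_i((I\times\mathbb T)\cup(\mathbb T\times I))\le2m/l$. Choose a branch of $\arg$ with its cut in $I$, and put $v_r:=\exp(ir\arg v)$ for $0\le r\le1$. The function $\exp(ir\arg)$ is $l$-Lipschitz off $I$, which gives \eqref{log}.

\emph{Step 3.} Let $(f_i)$ be $L^2$-dense in the $L^2$-unit ball of $\Sc$. By (Q1) it suffices to treat these functions. By Step 1, (Q1) and compactness, there are nodes $t_j\uparrow\infty$ and unitaries $u_j$ such that, for each $i$,
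$$\sup_{t_j\le t\le t_{j+1}}\|u_j\varphi_t(f_i)u_j^*-\psi_t(f_i)\|_{2,t}\to0 .$$
Then the commutator of $u_j^*u_{j+1}$ with $\varphi_{t_{j+1}}(f_i)$ tends to zero in $\|\cdot\|_{2,t_{j+1}}$. Apply Step 2 to $u_j^*u_{j+1}$, letting $m$ and $l$ grow slowly with $j$ and keeping $m/l\to0$. This gives a path from $u_j$ to $u_{j+1}$. Run it on a sufficiently short interval ending at $t_{j+1}$, and keep $u_t=u_j$ on the rest of $[t_j,t_{j+1}]$.
\end{proof}

\subsection{The trace-kernel ideal}
Let $\Jc$ consist of those $x\in\Bc$ such that, for every $\varepsilon>0$, the number of singular values of $x_t$ exceeding $\varepsilon$ is $o(d_t)$. It is a closed ideal containing $C_0([1,\infty),\Kc)$. It also contains every $x\in\Bc$ with $\|x_t\|_{2,t}\to0$. Let $J$ be its image in $\Bc_\infty$.

\begin{lemma}\label{K0}
The composition of $K_0(J)\to K_0(\Bc_\infty)$ with the index map is injective.
\end{lemma}

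\begin{proof}
We may replace $J$ by $\Jc$. Let $[p]-[P]$ have index zero, where $p\in M_r(\widetilde\Jc)$ is a projection with scalar part $P$. Put $\varepsilon:=1/20$. Choose nodes $1=t_0<t_1<\cdots\to\infty$ with gaps $\le1$, such that $p_t$ varies by less than $\varepsilon$ between consecutive nodes.

Let $H_j\subset H^r$ be the smallest $P$-invariant subspace containing the spectral subspace of $|p_{t_j}-P|$ for $(\varepsilon,\infty)$. Then $\dim H_j=o(d_{t_j})$. Let $E_j$ be the projection onto $H_j$. Interpolate linearly between the operators $P+E_j(p_{t_j}-P)E_j$, and take spectral projections for $(1/2,\infty)$. We get a projection $p'$ with $\|p-p'\|<1$. It agrees with $P$ on $H_j^\perp$ at $t_j$, and on $(H_j+H_{j+1})^\perp$ throughout $[t_j,t_{j+1}]$.

Since the index is zero, there are unitaries $w_j$ of $H_j$, extended by the identity, with $w_jPw_j^*=p'_{t_j}$. The stabilizer of $P$ in the unitary group of $H_j+H_{j+1}$ is connected. So we can join $w_j$ to $w_{j+1}$ in that group by a path $w_t$ with $w_tPw_t^*=p'_t$. Then $w\in1+M_r(\Jc)$, and $[p]=[p']=[P]$.
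\end{proof}

The next two lemmas are an absorption theorem of Voiculescu--Kasparov type for a quantization $\varphi$.

\begin{lemma}\label{mult}
Let $\alpha\colon\widetilde A\to M_r(\CC)$ be completely positive, $F\subset\widetilde A$ finite and $\varepsilon>0$. There is $c>0$ such that the following holds for all large $t$. For every $p\le cd_t$ and every subspace $V\subset H$ with $\dim V\le cd_t$, there is an operator $v\colon\CC^r\otimes\CC^p\to V^\perp$ with
$$\|v^*\varphi_t(a)v-\alpha(a)\otimes1\|\le\varepsilon\qquad(a\in F).$$
\end{lemma}

\begin{proof}
It suffices to treat $p=1$. Indeed, after decreasing $c$, we can then choose $v_1,\dots,v_p$ successively, the range of each being orthogonal to $V$ and to the ranges of $\varphi_t(a)v_i$ for all earlier $i$ and all $a\in F\cup F^*$. The compression is then block diagonal.

The map $\alpha$ corresponds to the positive functional $\theta([a_{ij}]):=\sum\alpha(a_{ij})_{ij}$ on $M_r(\widetilde A)$. The case $p=1$ asks us to approximate $\theta$, on a given finite set, by $\langle\varphi_t(\cdot)\xi,\xi\rangle$ with $\xi\in(V^\perp)^r$. Consider the functionals for which this is possible for every finite set and every tolerance, with some $c>0$ and for all large $t$. They form a weak$^*$ closed set, stable under positive multiples. It is also stable under sums, by the orthogonal choice just used. So we may assume that $\theta$ is a pure state.

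Let $0<\sigma<1$. By excision \cite[Prop.~2.2]{AAP86}, there is a positive $e\in M_r(\widetilde A)$ of norm one with $\|eae-\theta(a)e^2\|<\sigma$ on the given finite set. Let $H_t$ be the spectral subspace of $\varphi_t(e)$ for $(1-\sigma,\infty)$. For large $t$, every unit vector in $H_t$ approximates $\theta$ on that set within $O(\sigma)$. It remains to show that $\liminf\dim H_t/d_t>0$, for then $H_t$ meets $(V^\perp)^r$ nontrivially when $c$ is small.

Suppose not, and let $a\in\widetilde A$ be a nonzero entry of $(e-1+\sigma)_+$. Along some sequence, $\varphi_t(a)$ is within $o(1)$ of a bounded family of operators of rank $o(d_t)$. Hence $\|\varphi_t(a)\varphi_t(f)\|_{2,t}\to0$ along that sequence, for every $f\in\Sc$. But by (Q1)--(Q3) this quantity tends to $\|\lambda(a)f\|_2$. Thus $\lambda(a)=0$, a contradiction.
\end{proof}

\begin{lemma}\label{absorb}
Let $J_0\subset J$ be a separable $C^*$-subalgebra, $E$ a countably generated Hilbert $J_0$-module, and $\sigma\colon\widetilde A\to\mathcal L(E)$ a unital representation. There is a linear map $W\colon E\to J$ such that $J_0\cdot W(E)=0$ and
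\begin{equation}\label{W}
W(\xi)^*\varphi(a)W(\xi')=\langle\xi,\sigma(a)\xi'\rangle\qquad(\xi,\xi'\in E,\ a\in\widetilde A).
\end{equation}
\end{lemma}

\begin{proof}
Choose dense sequences $(\xi_i)$ in $E$, $(b_l)$ in $J_0$, and $(a_l)$ in $\widetilde A$ with $a_1=1$. Lift $b_l$ and $\langle\xi_i,\sigma(a_l)\xi_{i'}\rangle$ to functions $b_l(t)$ and $\eta_{ii'l}(t)$ in $\Jc$.

\emph{Step 1.} For each $m$ there are $c_m>0$ and a function $\rho_m(t)=o(d_t)$ with the following property. For all large $t$ and all $V$ with $\dim V\le c_md_t$, there is a row $w=(w_1,\dots,w_m)\colon H^m\to V^\perp$ of rank $\le\rho_m(t)$ such that
\begin{equation}\label{stage}
\|w_i^*\varphi_t(a_l)w_{i'}-\eta_{ii'l}(t)\|<\tfrac1m,\qquad\|b_l(t)w_i\|<\tfrac1m\qquad(i,i',l\le m).
\end{equation}

To see this, consider the completely positive map $a\mapsto[\langle\xi_i,\sigma(a)\xi_{i'}\rangle]\in M_m(J)$. As $\widetilde A$ is nuclear, it can be approximated on $a_1,\dots,a_m$ by $\beta\circ\alpha$, where $\alpha\colon\widetilde A\to M_r(\CC)$ and $\beta\colon M_r(\CC)\to M_m(J)$ are completely positive. Taking the square root of the Choi matrix of $\beta$, we write $\beta(x)=y^*(x\otimes1)y$ for a finite rectangular matrix $y$ over $J$. Lift $y$ to $\Jc$. Up to a prescribed small error in norm, $y_t$ equals an operator $y_t'\colon H^m\to\CC^r\otimes H_t$, where $p:=\dim H_t=o(d_t)$.

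Enlarge $V$ by the spectral subspaces of $|b_l(t)|$, $l\le m$, above a small threshold. They have dimension $o(d_t)$. Take $v$ from Lemma~\ref{mult}, with $F=\{a_1,\dots,a_m\}$ and a small tolerance. Then $w:=vy_t'$ satisfies \eqref{stage}.

\emph{Step 2.} Choose nodes $t_j\uparrow\infty$ so closely spaced that the oscillation on $[t_j,t_{j+1}]$ of each of the functions $\varphi_t(a_l)$, $b_l(t)$, $\eta_{ii'l}(t)$ tends to zero. Let $m_j\to\infty$ so slowly that, for large $j$, Step 1 applies with $m=m_j$ and $t=t_j$, and
$$2m_j\,\rho_{m_{j-1}}(t_{j-1})\le c_{m_j}d_{t_j}.$$
Choose the rows $w^{(j)}$ successively. At stage $j$, let $V$ be spanned by the ranges of $\varphi_{t_j}(a_l)w^{(j-1)}$ and $\varphi_{t_j}(a_l)^*w^{(j-1)}$ for $l\le m_j$. Entries not defined in this way are set equal to zero. By \eqref{stage} with $l=1$, the norms $\|w_i^{(j)}\|$ are bounded in $j$ for each $i$.

For $t=(1-r)t_j+rt_{j+1}$ put
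$$w_i(t):=\sqrt{1-r}\,w_i^{(j)}+\sqrt r\,w_i^{(j+1)}.$$
Then $w_i\in\Bc$. The mixed terms in $w_i(t)^*\varphi_t(a_l)w_{i'}(t)$ tend to zero by the choice of $V$ and of the nodes. Hence
$$w_i(t)^*\varphi_t(a_l)w_{i'}(t)-\eta_{ii'l}(t)\to0,\qquad b_l(t)w_i(t)\to0 .$$
Let $W(\xi_i)$ be the class of $w_i$ in $\Bc_\infty$. It lies in $J$, because $W(\xi_i)^*W(\xi_i)\in J$. The case $a=1$ of \eqref{W} shows that $W$ extends to a linear isometry on $E$. The required identities follow by continuity.
\end{proof}

\subsection{Proof of Proposition~\ref{unique}}
We use the following result \cite[Thm.~3.8]{DE01}. Let $A$ and $J_0$ be separable, and let $\varphi,\psi\colon A\to\mathcal M(J_0)$ be $*$-homomorphisms with $(\varphi-\psi)(A)\subseteq J_0$ and $[\varphi,\psi]=0$ in $KK(A,J_0)$. Then there are a representation $\sigma$ of $A$ on $E=\ell^2(J_0)$ and a norm-continuous path of unitaries $1+k_s$, $s\ge0$, with $k_s\in\Kc(J_0\oplus E)$, such that for all $a\in A$
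\begin{equation}\label{DE}
(1+k_s)(\varphi\oplus\sigma)(a)(1+k_s)^*-(\psi\oplus\sigma)(a)\to0\qquad(s\to\infty).
\end{equation}

Conjugation by a unitary path preserves (Q1)--(Q3) and the index. By Lemma~\ref{tracial} we may therefore assume that $(\varphi-\psi)(A)\subseteq J$. Take a separable $C^*$-subalgebra $D\subset\Bc_\infty$ containing $\varphi(A)$ and $\psi(A)$, and put $J_0:=D\cap J$.

As $A$ is $KK$-equivalent to $\CC$, evaluation at $\gamma$ identifies $KK(A,J_0)$ with $K_0(J_0)$. The element corresponding to $[\varphi,\psi]$ maps to $\varphi_*\gamma-\psi_*\gamma$ in $K_0(\Bc_\infty)$, which has index zero. By Lemma~\ref{K0} this element vanishes in $K_0(J)$. By continuity of $K_0$, it vanishes in $K_0(J_0)$ once $D$ is large enough. So we obtain \eqref{DE}.

Extend $\sigma$ unitally, take $W$ from Lemma~\ref{absorb}, and define $W'\colon J_0\oplus E\to J$ by $W'(x,\xi):=x+W(\xi)$. Since $J_0\varphi(\widetilde A)\subseteq J_0$ and $J_0W(E)=0$, the map $W'$ satisfies \eqref{W} with $\varphi\oplus\sigma$ in place of $\sigma$. Expanding the square of the difference gives
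$$\varphi(a)W'(\zeta)=W'((\varphi\oplus\sigma)(a)\zeta).$$
As $W'$ preserves inner products, the assignment $\zeta\langle\zeta',\cdot\rangle\mapsto W'(\zeta)W'(\zeta')^*$ extends to a $*$-homomorphism $\Theta\colon\Kc(J_0\oplus E)\to J$. It is the identity on the corner $J_0$, and $\varphi(a)\Theta(k)=\Theta((\varphi\oplus\sigma)(a)k)$.

Put $U_s:=1+\Theta(k_s)$. The expression in \eqref{DE} lies in $\Kc(J_0\oplus E)$, and $\Theta$ maps it to $U_s\varphi(a)U_s^*-\psi(a)$. Hence the latter tends to zero in $\Bc_\infty$.

Lift $s\mapsto U_s$ to a norm-continuous path $s\mapsto\widetilde U_s\in1+\Bc$. Let $s(t)\to\infty$ be continuous, and put $x_t:=\widetilde U_{s(t)}(t)$. Suppose that $s(t)$ grows slowly enough. By compactness of bounded $s$-intervals and separability of $A$, we then have $x_t^*x_t\to1$, $x_tx_t^*\to1$, and $x_t\varphi_t(a)x_t^*-\psi_t(a)\to0$ for all $a$. Let $u_t$ be the unitary part of $x_t$ for large $t$, extended as a constant to small $t$. \qed

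\subsection{Proofs of Theorems~\ref{sympl} and~\ref{thmC}}

\begin{proof}[Proof of Theorem~\ref{sympl}]
Let $\omega_s$, $0\le s\le1$, be the path. Rescaling a cocycle does not change the group, so we may assume that $|\Pf\omega_s|$ is constant.

In exponential coordinates, a Lie algebra cocycle $\omega$ integrates to a polynomial group cocycle that depends linearly on $\omega$. Let $*_\omega$ be the corresponding twisted convolution on $\Sc$. The involution does not depend on $\omega$. Since $N$ is amenable, the twisted group algebras $C^*(N,\omega)$ form a continuous field over the space of cocycles, in which the elements of $\Sc$ are continuous sections \cite{Ri89}. Decomposition over $\exp\RR Z$ identifies $C^*(G_\omega)$ with the algebra of $C_0$-sections of the field $h\mapsto C^*(N,h\omega)$ over $\RR$ \cite{PR92}. The fibre at $h=0$ is $A$.

If $\omega$ is nondegenerate, the hyperplane $\{Z=1\}$ is a single coadjoint orbit of $G_\omega$. By \cite{MW73} we then have $C^*(N,\omega)\simeq\Kc$, and the irreducible representation satisfies
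\begin{equation}\label{MW}
\Tr(\pi_\omega(f)^*\pi_\omega(f))=c_N\,|\Pf\omega|^{-1}\|f\|_2^2\qquad(f\in\Sc),
\end{equation}
where $c_N$ does not depend on $\omega$. Hence the field $(s,h)\mapsto C^*(N,h\omega_s)$ over $[0,1]\times(\RR\setminus\{0\})$ has continuous trace. Its base is finite-dimensional with contractible components, so it is trivial by the Dixmier--Douady theorem \cite[\S10.8]{Di77}. We may thus realize the representations $\pi_{h\omega_s}$ on $H$ so that $\pi_{h\omega_s}(f)$ is norm-continuous in $(s,h)$.

Put $\varphi_t^{s,\pm}:=\pi_{\pm\omega_s/t}|_\Sc$. These are quantizations with the same function $d_t=c_N|\Pf\omega_0|^{-1}t^k$:
\begin{itemize}
\item (Q1) follows from \eqref{MW} and norm-continuity.
\item (Q2) holds because $f*_{\pm\omega_s/t}g\to f*g$ in $L^1$ and in $L^2$.
\item (Q3) follows from continuity of the field at $0$.
\end{itemize}
The limits in (Q2) and (Q3) are uniform in $s$. So $\varphi^{0,\pm}$ and $\varphi^{1,\pm}$ are homotopic asymptotic morphisms, and they have the same index. Proposition~\ref{unique} gives unitary paths $u_t^\pm$ that conjugate $\varphi^{0,\pm}$ asymptotically to $\varphi^{1,\pm}$.

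In our trivialization, $C^*(G_{\omega_s})$ is the algebra of pairs $(a,x)$ with the following properties. We have $a\in A$; the function $x\in C_b(\RR\setminus\{0\},\Kc)$ vanishes at $\pm\infty$; and $t\mapsto x(\pm1/t)$ represents $\varphi^{s,\pm}(a)$ in $\Bc_\infty$. Define $u(\pm h):=u^\pm_{\max(1,1/h)}$ for $h>0$. Then $(a,x)\mapsto(a,uxu^*)$ is a $*$-isomorphism of $C^*(G_{\omega_0})$ onto $C^*(G_{\omega_1})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Let $\n$ be the free two-step nilpotent Lie algebra on $X_1,X_2,X_3$, with $Y_1,Y_2,Y_3$ as in the statement. Let $\omega_s$ pair $X_i$ with $Y_i$, with the values $1$, $s$, $-1-s$, and vanish on all other pairs of basis vectors. It is a cocycle because these values have sum zero, and it is nondegenerate because none of them vanishes. We have $G_s=G_{\omega_s}$. By Theorem~\ref{sympl}, the algebras
$$C^*(G_s\times\RR^m)=C^*(G_s)\otimes C_0(\RR^m),\qquad 0<s\le1,$$
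are all isomorphic.

Let $\g$ be the Lie algebra of $G_s\times\RR^m$, and let $V\simeq\RR^3$ be its quotient by the sum of $[\g,\g]$ and the centre. The triple bracket descends to $V$ and takes values in the line $[\g,[\g,\g]]=\RR Z$. It is given by
$$[u,[v,w]]=\det(M_su,v,w)\,Z,\qquad M_s:=\operatorname{diag}(1,s,-1-s).$$
So the isomorphism class of $\g$ determines $M_s$ up to conjugation and a nonzero scalar factor. Exactly two eigenvalues of $M_s$ have the same sign, and their ratio is $s^{\pm1}$. This determines $s\in(0,1]$.
\end{proof}

\begin{remark}
The symplectic cocycles on $\n$ form a semialgebraic set, which has finitely many components. So for each fixed $N$, the groups $G_\omega$ have only finitely many $C^*$-algebras up to isomorphism. The counterexamples above are three-step nilpotent. We do not decide whether two-step counterexamples exist; by Theorem~\ref{thmB} they too would have dimension at least $7$.
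\end{remark}

\end{document}
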